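\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newenvironment{pf}{\paragraph{{\sc Proof}}}{\qed\par\medskip}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\K}{\mathbb K}
\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\sfk}{\mathsf k}
\newcommand{\sfh}{\mathsf h}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
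\newcommand{\cR}{\mathcal R}
\newcommand{\ten}{\otimes}
\newcommand{\tw}{\circledast}
\newcommand{\Mns}{\mathsf{Mns}}
\newcommand{\aand}{\qquad\text{and}\qquad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\End}{End}

\title[Coxeter structures without universality]
{Rigidity of Coxeter structures on\\ Kac--Moody algebras without universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a Kac--Moody algebra with symmetrisable Cartan matrix.
Appel and Toledano Laredo proved a uniqueness theorem for braided Coxeter
structures on integrable, category $\cO$ modules over $\g$. It assumes that
the structures are formal deformations, that they are universal, and that
$\g$ is diagrammatic or extended. We remove these three assumptions. Over
any local algebra of characteristic zero, every braided Coxeter structure
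which respects weights comes from a multiparameter quantum group. It is
determined, up to an essentially unique equivalence, by three explicit
families of scalars. As an application, we prove that the monodromy of the
Casimir connection of $\g$ is given by the quantum Weyl group at every
non--rational value of the deformation parameter. Our main tool is a gluing
theorem for quantum groups of rank one, which takes the place of Hochschild
cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $\g$ be a symmetrisable Kac--Moody algebra with Dynkin diagram $D$.
A braided Coxeter category of type $D$ consists of a braided tensor category
for each subdiagram of $D$, tensor restriction functors between them, and a
local monodromy for each vertex \cite{ATL1}. The quantum group gives such a
structure on integrable, category $\cO$ modules over $\g$, and so do the KZ
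and Casimir connections. A uniqueness theorem identifies the two. This is how
the monodromy of the Casimir connection was computed, by Toledano Laredo for
semisimple $\g$ \cite{TL1,TL2}, and by Appel and Toledano Laredo in general
\cite{ATL3}.

\subsection{}

The uniqueness theorem in question is the main result of \cite{ATL2}.
It has three restrictions.
\begin{itemize}
\item The structures must be \emph{universal}, that is, their associators and
twists must come from a $\mathsf{PROP}$ of graded Lie bialgebras. This is
needed because the Hochschild cohomology of the completion of $U\g$ with
respect to category $\cO$ is not known \cite[\S1.3]{ATL2}, \cite[\S1]{ATL3}.
\item They must be formal deformations, with $R$--matrices
$\exp(\hbar\Omega_B/2)$.
\item The algebra $\g$ must be Cartan diagrammatic, or be replaced by a
central extension.
\end{itemize}

\subsection{}

The goal of this paper is to remove all three. We work over a commutative
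local algebra $\K$ over a field $\sfk$ of characteristic zero, for example
$\IC$, $\sfk[[\hbar]]$, or the ring $\IC\{\hbar\}$ of convergent series. We
prescribe the categories $\cO_B$, $B\subseteq D$, their tensor product
bifunctors and the restriction functors, but neither the associators nor the
braidings.

The categories $\cO_B$ may be those attached to the Levi subalgebras of an
arbitrary $\g$, or those used in \cite{ATL2}. All data are required to respect
weights (see \ref{ss:cox}). For the tensor structures this is automatic in
the first case. In the second case it is the weight--zero condition of
\cite[\S15]{ATL2}, which universal structures satisfy.

We attach to a braided Coxeter structure three families of scalars.
\begin{itemize}
\item For each vertex $i$, a character $\chi_i$ of the group of weights. It is
read off from the tensor products of modules of dimension at most two in
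$\cO_{\{i\}}$.
\item For each $B\subseteq D$, the scalars $b_B(\lambda,\mu)$ by which the
braiding of $\cO_B$ acts on products of highest weight vectors.
\item For each vertex $i$, the scalars $\sigma_i(\nu)$ by which the local
monodromy acts on one--dimensional modules.
\end{itemize}
Our main result is the following (see \ref{ss:main}).

\begin{theorem}\hfill
\begin{enumerate}
\item Any braided Coxeter structure identifies the $\cO_B$ with categories of
modules over the multiparameter quantum groups with parameters $\chi_i$,
compatibly with tensor products and restrictions.
\item Two structures are twist equivalent if and only if they have the same
invariants $(\chi_i,b_B,\sigma_i)$.
\item Any two twists between them differ by a unique gauge.
\end{enumerate}
\end{theorem}

\subsection{}

For formal deformations with $R$--matrices $\exp(\hbar\Omega_B/2)$, the
theorem shows exactly how much freedom there is once universality is dropped
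(Theorem \ref{ss:formal}). One may multiply the tensor structures by
alternating bicharacters of the weights, change the $\sigma_i$, and choose
between $q$ and $q^{-1}$ on each connected component of $D$. There is no
other freedom. The first two operations do give inequivalent structures,
already for the extended algebra of type $A_1$. For the diagrammatic
categories of a finite or affine $\g$ with its usual weight lattice they are
trivial, and only the choice between $q$ and $q^{-1}$ remains.

\subsection{}

The question of whether equivalences of Coxeter structures converge is raised
in \cite[\S1.7]{ATL2}. Taking $\K=\IC\{\hbar\}$ shows that, up to gauge, they
converge whenever the structures do (Corollary \ref{ss:conv}). It is further
conjectured in \cite[\S1.2]{ATL3} that the formal equivalence between the
monodromy of the Casimir connection and the quantum Weyl group can be
specialised to all non--rational values of the parameter $\sfh$. We prove the
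equivalence of representations which this conjecture predicts (see
\ref{ss:monodromy}).

\begin{theorem}
Let $\sfh\in\IC\setminus\IQ$ and $q=e^{\pi\sqrt{-1}\sfh}$. The equivariant
monodromy of the Casimir connection on an integrable highest weight module
$L(\lambda)$ is equivalent to the quantum Weyl group action on the simple
$U_q\g$--module of highest weight $\lambda$.
\end{theorem}

The action of $U_q\g$ on $L(\lambda)$ is given by an explicit formula, which
is meromorphic in $\sfh$ and regular at $0$. The proof uses neither the formal
theorem of \cite{ATL3} nor Etingof--Kazhdan quantisation.

\subsection{}

We now describe the method. In rank one, a direct computation produces
operators $E_i,F_i$ with the coproduct of a quantum group. The
De Concini--Procesi associators make these operators act, for all $i$, on the
same fibre functor. It remains to prove that $[E_i,F_j]=0$ for $i\neq j$. This
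commutator turns out to be skew--primitive, and it kills all highest weight
vectors because its weight is $\alpha_i-\alpha_j$. Since every weight vector
of $L(\lambda)$ is the leading term of a highest weight vector in some
$L(\lambda)\ten L(\mu)$, the commutator vanishes.

\subsection{}

Several ingredients have antecedents. The recovery of quantum group generators
from a tensor structure goes back to Kazhdan and Lusztig \cite{KL}, and the
autoequivalences of the category of $U_q\g$--modules were determined in finite
type by Neshveyev and Tuset \cite{NT}. Our computation in rank one is a graded
version of the Temperley--Lieb argument of Kazhdan and Wenzl \cite{KW}.
Leading terms of highest weight vectors are a standard tool, see for example
\cite{EV}. The character formula of Section \ref{s:qg} adapts Tanisaki's proof
for one parameter \cite{T}, by means of the Casimir operator of
Andruskiewitsch, Radford and Schneider \cite{ARS}.

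The use of the dynamical KZ equations to construct a twist, and the
factorisation of this twist along a wall, are due in the formal setting to
Toledano Laredo \cite{TL2}, see also \cite{ATL3,TLX}. For $\mathfrak{gl}_n$,
Xu obtained an action of the quantum group at every non--rational $\sfh$ from
Stokes matrices \cite{X}.

\subsection{}

We point out what is not claimed. The twists we construct are not asserted to
be universal when the structures are. Outside the formal case, we do not
determine which triples $(\chi_i,b_B,\sigma_i)$ occur. Finally, we do not treat
rational $\sfh$, and we do not compare our intertwiner term by term with the
formal one of \cite{ATL3}.

\subsection{Outline of the paper}

Section \ref{s:cox} contains the definitions. In Section \ref{s:qg}, we prove a
character formula for multiparameter quantum groups. Section \ref{s:one} deals
with rank one, and Section \ref{s:glue} with the gluing theorem. In Section
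\ref{s:main}, we prove the main theorem and apply it to formal deformations.
Section \ref{s:osc} contains an asymptotic result on connections with
oscillating coefficients. It is used in Section \ref{s:casimir} to compute the
monodromy of the Casimir connection.

\section{Braided Coxeter structures}\label{s:cox}

In this section, we fix the diagrammatic categories, and spell out for them
the definitions of \cite[\S14]{ATL2}.

\subsection{Kac--Moody algebras \cite{K}}

Let $\sfk$ be a field of characteristic zero, and $\K$ a commutative local
$\sfk$--algebra with maximal ideal $\m$. Let $(a_{ij})$ be a generalised Cartan
matrix with Dynkin diagram $D$, and $d_i$ positive integers such that
$d_ia_{ij}=d_ja_{ji}$. Fix a finite--dimensional space $\h$, and linearly
independent families $h_i\in\h$ and $\alpha_i\in\h^*$ with
$\alpha_j(h_i)=a_{ij}$. We do not assume that $\dim\h$ is minimal, so that the
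extended algebras of \cite{ATL2} are included. Let $\g$ be the corresponding
Kac--Moody algebra, with generators $e_i,f_i$ and simple reflections $s_i$. We
normalise the invariant form by $(\alpha_i,\lambda)=d_i\lambda(h_i)$.

\subsection{Diagrammatic categories}\label{ss:cats}

Choose, for any $B\subseteq D$, a subspace $\h_B\subseteq\h$ and a subgroup
$P_B\subseteq\h_B^*$ with the following properties.
\begin{itemize}
\item The $h_i$, $i\in B$, lie in $\h_B$, and the $\alpha_i$, $i\in B$, are
linearly independent on $\h_B$.
\item The $h_i$, $i\in B$, take integer values on $P_B$. For $i\in B$, the
group $P_B$ contains $\alpha_i$, and an element $\omega_i$ such that
$\omega_i(h_j)=\delta_{ij}$ for all $j\in B$.
\item If $B'\subseteq B$, then $\h_{B'}\subseteq\h_B$, and restriction maps
$P_B$ to $P_{B'}$.
\end{itemize}
Let $\g_B$ be generated by $\h_B$ and $\{e_i,f_i\}_{i\in B}$. The choice
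$\h_B=\h$ is always possible, and gives the Levi subalgebras. The diagrammatic
subalgebras of \cite{ATL2} are also of this form, with $\h_\emptyset=0$.

For a dominant $\lambda\in P_B$, let $L(\lambda)$ be the simple $\g_B$--module
with highest weight vector $v_\lambda$, with scalars extended to $\K$. Let
$\cO_B$ be the category of $\g_B\ten\K$--modules which are isomorphic to direct
sums of the $L(\lambda)$. By complete reducibility \cite[\S10.7]{K}, these
categories are stable under tensor products and restrictions. We write $i$ for
$\{i\}$ in subscripts.

By a \emph{natural operator} we mean a $\K$--linear endomorphism of $V$, or of
$V\ten W$, which is natural in $V,W\in\cO_B$. It is determined by its values on
the modules $L(\lambda)$, and these values are arbitrary. If $X$ is a natural
operator in one variable, $\Delta(X)$ denotes its value on $V\ten W$. By the
first property above, a natural operator on $\cO_{B'}$ whose weight is a sum of
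roots of $\g_{B'}$ has the same weight with respect to $\h_B$ on objects of
$\cO_B$.

\begin{remark}
The weight spaces of $L(\lambda_1)\ten\cdots\ten L(\lambda_n)$ have finite
rank. For $\K=\sfk[[\hbar]]$, the structures defined below are therefore the
same whether or not the modules are $\hbar$--adically completed.
\end{remark}

\subsection{Coxeter structures}\label{ss:cox}

Let $\Mns(B,B')$ be the set of maximal nested sets on $B$ relative to $B'$, and
$\Mns(B)=\Mns(B,\emptyset)$ \cite[\S11]{ATL2}. We only use three facts: these
sets are non--empty, $\Mns(B,B)$ and $\Mns(\{i\})$ have one element, and union
is an associative operation $\Mns(B,B')\times\Mns(B',B'')\to\Mns(B,B'')$.

\begin{definition}
A \emph{braided Coxeter structure} $\C$ on $\{\cO_B\}$ consists of the
following data.
\begin{itemize}
\item {\bf Constraints.} For any $B$, an associativity constraint $\Phi_B$ and
a braiding $\beta_B$ on $(\cO_B,\ten)$, with $\Phi_\emptyset=1$.
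\item {\bf Tensor structures.} For any $\F\in\Mns(B,B')$, a natural
$\g_{B'}$--linear automorphism $J=J_\F$ of $V\ten W$, $V,W\in\cO_B$. It is the
identity if $V$ or $W$ is the unit, and
$\Phi_BJ_{12,3}J_{12}=J_{1,23}J_{23}\Phi_{B'}$.
\item {\bf De Concini--Procesi associators.} For any $\F,\G\in\Mns(B,B')$, a
natural $\g_{B'}$--linear automorphism $\Upsilon=\Upsilon_{\G\F}$ of
$V\in\cO_B$ such that $\Delta(\Upsilon)J_\F=J_\G(\Upsilon\ten\Upsilon)$.
\item {\bf Local monodromies.} For any $i$, an invertible natural operator
$S_i$ on $\cO_i$ such that
\begin{equation}\label{eq:coprod}
J_i^{-1}\,\beta_i^{\rm op}\,\Delta(S_i)\,J_i=
\beta_\emptyset^{\rm op}\,(S_i\ten S_i),
\qquad\text{where }\beta^{\rm op}_{V,W}=\beta_{W,V}^{-1}.
\end{equation}
\end{itemize}
These satisfy $\Upsilon_{\cH\F}=\Upsilon_{\cH\G}\Upsilon_{\G\F}$ and, for
$\F,\G\in\Mns(B,B')$ and $\F',\G'\in\Mns(B',B'')$,
\[J_{\F\cup\F'}=J_\F J_{\F'}\aand
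\Upsilon_{\G\cup\G',\F\cup\F'}=\Upsilon_{\G\F}\Upsilon_{\G'\F'}.\]
Finally, the data \emph{respect weights}: $J_\F$ and $\Upsilon_{\G\F}$ commute
with $\h_B$, and $S_i$ maps $V_\mu$ to $V_{s_i\mu}$.
\end{definition}

The definition in \cite{ATL2} also imposes braid relations on the $S_i$. We
shall not need them.

\subsection{Twists and gauges}

A \emph{twist} $(u,\Theta)$ from $\C$ to $\C'$ consists of the following data.
\begin{itemize}
\item For any $B$, a tensor structure $\Theta_B$ which makes the identity a
braided tensor functor $(\cO_B,\Phi_B,\beta_B)\to(\cO_B,\Phi'_B,\beta'_B)$, with
$\Theta_\emptyset=1$.
\item For any $\F\in\Mns(B,B')$, a natural $\g_{B'}$--linear automorphism
$u_\F$ of $V\in\cO_B$ which commutes with $\h_B$, with
$u_{\F\cup\F'}=u_\F u_{\F'}$.
\end{itemize}
These are required to satisfy
\begin{equation}\label{eq:twist}
\Delta(u_\F)J_\F\Theta_{B'}=\Theta_BJ'_\F(u_\F\ten u_\F),\qquad
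\Upsilon'_{\G\F}u_\F=u_\G\Upsilon_{\G\F},\qquad
S_i'u_i=u_iS_i.
\end{equation}
A \emph{gauge} is a family of automorphisms $z_B$ of the identity functors of
the $\cO_B$, with $z_\emptyset=1$. It replaces $u_\F$ by $z_Bu_\F z_{B'}^{-1}$,
and $\Theta_B$ by $\Delta(z_B)\Theta_B(z_B\ten z_B)^{-1}$. Twists and gauges are
the $1$-- and $2$--isomorphisms of \cite[\S14]{ATL2} which respect weights and
lie over the identity functors.

\subsection{Twisted tensor products}\label{ss:tw}

Let $J$ be an invertible natural operator of weight zero on $V\ten W$,
$V,W\in\cO_B$, which is the identity if $V$ or $W$ is the unit. Denote by
$V\tw W$ the object of $\cO_B$ obtained by letting $X\in\g_B$ act on $V\ten W$
as $J^{-1}\Delta(X)J$. Any natural operator $X$ acts on $V\tw W$ by the same
formula. The ordinary tensor product of two morphisms is a morphism for $\tw$.

We say that $J$ is \emph{associative} if
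$J_{1,23}J_{23}(J_{12,3}J_{12})^{-1}$ is $\g_B$--linear. In that case
$(U\tw V)\tw W=U\tw(V\tw W)$. In a braided Coxeter structure, $J_\F$ is
associative for any $\F\in\Mns(B)$, and $J_\F^{-1}\beta_BJ_\F$ is a braiding for
the strictly associative product $\tw$.

\section{Multiparameter quantum groups}\label{s:qg}

In this section, we prove that the simple integrable modules over a
multiparameter quantum group have the classical characters. Until the end of
Section \ref{s:glue}, we fix $B$ and omit it from the notation.

\subsection{Admissible characters}

Let $\chi_i:P\to\K^\times$, $i\in B$, be characters. Set
$p_i=\chi_i(\alpha_i)$ and $(n)_p=(p^n-1)/(p-1)\in\IZ[p^{\pm1}]$. On a
$P$--graded module, let $K_i$ and $K_i'$ act in weight $\mu$ by $\chi_i(\mu)$ and
$\chi_i(s_i\mu)=\chi_i(\mu)p_i^{-\mu(h_i)}$ respectively.

A \emph{$\chi$--module} is a $P$--graded $\K$--module with operators $E_i,F_i$
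of weights $\alpha_i,-\alpha_i$ such that
\begin{equation}\label{eq:rel}
[E_i,F_j]=\delta_{ij}\,K_i'\,(h_i)_{p_i}.
\end{equation}
On a tensor product, we let $E_i,F_i$ act by
\begin{equation}\label{eq:Delta}
E_i\ten1+K_i\ten E_i\aand F_i\ten K_i'+1\ten F_i.
\end{equation}
The commutator $[E_i,F_j]$ then acts by
\begin{equation}\label{eq:comm}
[E_i,F_j]\ten K_j'+K_i\ten[E_i,F_j]+c_{ij}\,F_jK_i\ten E_iK_j',
\end{equation}
where $c_{ij}=\chi_i(\alpha_j)^{-1}-\chi_j(s_j\alpha_i)$. Note that $c_{ii}=0$.

\begin{definition}
The family $\chi=(\chi_i)$ is \emph{admissible} if $(n)_{p_i}$ is invertible for
all $i$ and $n\geq1$, and $c_{ij}=0$ for all $i,j$. The second condition reads
$\chi_i(\alpha_j)\chi_j(\alpha_i)=p_j^{a_{ji}}$.
\end{definition}

By \eqref{eq:comm}, tensor products of $\chi$--modules are $\chi$--modules when
all $c_{ij}$ vanish. For $\chi_i(\mu)=q^{d_i\mu(h_i)}$, one recovers the
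relations and coproduct of $U_q\g$ in \cite{L} upon replacing $E_i$ by
$q^{d_i}E_i$.

\subsection{Characters}\label{ss:char}

The \emph{depth} of a vector of weight $\lambda-\gamma$ in a module of highest
weight $\lambda$ is $\hgt\gamma$. For a word $\mathbf i=(i_1,\dots,i_n)$ of weight
$\gamma=\sum\alpha_{i_s}$, set $E_{\mathbf i}=E_{i_1}\cdots E_{i_n}$, and define
$F_{\mathbf i}$ in the same way. If $v$ has weight $\lambda$ and is killed by all
$E_i$, then
$E_{\mathbf i}F_{\mathbf j}v=\mathsf{Sh}_{\lambda,\gamma}(\mathbf i,\mathbf j)v$
for words $\mathbf i,\mathbf j$ of weight $\gamma$. The Shapovalov matrix
$\mathsf{Sh}_{\lambda,\gamma}$ only depends on $\chi,\lambda,\gamma$. Its
computation uses \eqref{eq:rel} only on vectors of depth less than $\hgt\gamma$.

\begin{proposition}
If $\chi$ is admissible and $\lambda$ is dominant, the rank of
$\mathsf{Sh}_{\lambda,\gamma}$ modulo $\m$ is equal to the rank of
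$L(\lambda)_{\lambda-\gamma}$.
\end{proposition}

\begin{pf}
We may replace $\K$ by the algebraic closure of $\K/\m$. The claim is then that
the simple $\chi$--module $L_\chi(\lambda)$ of highest weight $\lambda$ has the
same character as $L(\lambda)$.

We first reduce to a connected diagram. After replacing $E_i$ by
$K_i'^{-1}E_i$, the relations read
$E_iF_j-\chi_j(\alpha_i)^{-1}F_jE_i=\delta_{ij}(h_i)_{p_i}$. Let $t$ be a
bicharacter of the root lattice. On vectors of weight $\lambda-\gamma$, multiply
$F_j$ by $t(\alpha_j,\gamma)$ and $E_i$ by $t(\alpha_i,\gamma-\alpha_i)^{-1}$. This
multiplies $\chi_j(\alpha_i)$ by $t(\alpha_i,\alpha_j)/t(\alpha_j,\alpha_i)$ in the
relations. We may therefore assume that $\chi_j(\alpha_i)=1$ whenever
$p_i^{a_{ij}}=1$. The simple module is then a tensor product over the connected
components of $B$, so we may assume that $B$ is connected.

Each $p_i$ is either $1$ or not a root of unity, and
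$p_i^{a_{ij}}=p_j^{a_{ji}}$. If some $p_i$ is $1$, then all are. The relations are
then the classical ones, and there is nothing to prove.

Assume now that no $p_i$ is a root of unity. We return to \eqref{eq:rel}, and
rescale $E_i$ so that $[E_i,F_i]=K_i-K_i'$. Let $U$ be the Hopf algebra of
\cite[\S3]{ARS}, in which the $E_i$ and the $F_i$ generate Nichols algebras $U^+$
and $U^-$. We use its following standard properties. It has a triangular
decomposition, and the quantum Serre relations hold in $U^\pm$. Define maps
$r_i,l_i$ on $U^+$ by $[y,F_i]=r_i(y)K_i-K_i'l_i(y)$. Then there is a
non--degenerate graded pairing of $U^+$ and $U^-$ for which $r_i$ and $l_i$ are
the transposes of right and left multiplication by $F_i$.

Let $x\mapsto\widehat x$ be the antihomomorphism $U^-\to U$ with
$\widehat F_i=F_iK_i'^{-1}$, which is the antipode up to signs. Let $\{x_b\}$ and
$\{y_b\}$ be dual homogeneous bases of $U^-$ and $U^+$. As in \cite[\S6.1]{L} and
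\cite[\S4]{ARS}, the operator $C=\sum_b\widehat x_by_b$ acts on any module whose
weights are bounded above, and
\[CF_i=\sum_b\left(\widehat x_bF_iy_b+\widehat{x_bF_i}\,y_bK_i
-\widehat{F_ix_b}\,K_i'y_b\right)=F_i\,C\,p_i^{h_i}.\]
This determines the eigenvalues of $C$ on the Verma module $M(\lambda)$.

Since $B$ is connected, there is a homomorphism $\K^\times\to\IQ$ which maps each
$p_i$ to $d_i$. It maps the eigenvalues of $C$ on $M(\lambda)_{\lambda-\gamma}$ to
$(\lambda+\rho,\gamma)-(\gamma,\gamma)/2$, where $\rho(h_i)=1$ for all $i$. On the
other hand, $C$ fixes the highest weight vector of any simple subquotient of
$M(\lambda)$. As in \cite[\S9.8]{K}, it follows that
\[\ch L_\chi(\lambda)=\ch U^-\cdot\sum_\gamma n_\gamma e^{\lambda-\gamma},\]
where $n_0=1$ and the sum is over the $\gamma\geq0$ such that
$2(\lambda+\rho,\gamma)=(\gamma,\gamma)$.

By the Serre relations, $E_i$ and $F_i$ act locally nilpotently on
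$L_\chi(\lambda)$, and on the quotient $U^-/U^-F_i$ of $M(0)$. The characters of
these two modules are therefore $s_i$--invariant. Since $p_i$ is not a root of
unity, $F_i$ is not a zero divisor in $U^-$, so the second character is
$(1-e^{-\alpha_i})\ch U^-$. Hence $e^\rho/\ch U^-$ is anti--invariant under the
Weyl group. The argument of \cite[\S10.4]{K} now gives
\[\ch L_\chi(\lambda)=\ch U^-\cdot\sum_w(-1)^{\ell(w)}e^{w(\lambda+\rho)-\rho}.\]
The case $\lambda=0$ determines $\ch U^-$, and we obtain the Weyl--Kac formula.
\end{pf}

\section{Structures of rank one}\label{s:one}

In this section, we assume that $B$ has one vertex, and we omit its index. We
fix an associative $J$ as in \ref{ss:tw}, and construct from it a quantum group
of rank one.

\subsection{Non--degeneracy}\label{ss:nondeg}

Let $V=L(\omega)$ and $\delta=2\omega-\alpha$. Set $x=v_\omega$, and choose a
generator $y$ of $V_{\omega-\alpha}$. Then $V\tw V\cong L(2\omega)\oplus L(\delta)$,
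and $L(\delta)$ has rank one. The projection $\pi$ onto $L(\delta)$ has the form
$w\,\varphi(\cdot)$, where
\[w=a\,x\ten y+a'\,y\ten x,\qquad\varphi(x\ten y)=c,\qquad
\varphi(y\ten x)=c',\qquad ac+a'c'=1.\]
We regard $w$ and $\varphi$ as morphisms from and to $L(\delta)$. We say that $J$
is \emph{non--degenerate} if $a,a',c,c'$ are invertible, and we then set
$p=a'c'/ac$.

\begin{lemma}
If $\tw$ admits a braiding, then $J$ is non--degenerate. Moreover, the ratio $r$
of the eigenvalues of the braiding on $L(\delta)$ and on $L(2\omega)$ satisfies
$(r+p)(r+p^{-1})=0$.
\end{lemma}

\begin{pf}
The braiding of $V\tw V$ is an invertible multiple of $\beta=1-\theta\pi$, where
$\theta=1-r$. Consider the weight space of $V\tw V\tw V$ of weight
$3\omega-\alpha$. On it, $\pi_{12}$ and $\pi_{23}$ are idempotents of rank one. Their
images are spanned by $w\ten x$ and $x\ten w$, so that $\pi_{12}\neq\pi_{23}$ modulo
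$\m$. Moreover, $\pi_{12}\pi_{23}\pi_{12}=\tau\pi_{12}$ and
$\pi_{23}\pi_{12}\pi_{23}=\tau\pi_{23}$, where $\tau=aa'cc'$.

By naturality of the braiding,
$\beta_{12}\beta_{23}\pi_{12}=\pi_{23}\beta_{12}\beta_{23}$. Hence $\theta\notin\m$. The
braid relation reads $\theta(1-\theta+\theta^2\tau)(\pi_{12}-\pi_{23})=0$. Thus
$(1-r)^2\tau=-r$, and $\tau$ is invertible. The last claim follows on substituting
$\tau=p/(1+p)^2$.
\end{pf}

\begin{remark}
The braiding cannot be omitted. The tensor product of crystals, which admits no
braiding \cite{HK}, gives an associative $J$ with $\tau=0$.
\end{remark}

\subsection{Reconstruction}\label{ss:rankone}

\begin{theorem}
Assume that $J$ is associative and non--degenerate. There is a unique triple
consisting of a character $\chi$ of $P$ and natural operators $E,F$ of weights
$\alpha,-\alpha$ such that $Fx=y$, the relation \eqref{eq:rel} holds, and $E,F$ act
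on all products $\tw$ by \eqref{eq:Delta}. The character $\chi$ is admissible, and
$\chi(\alpha)=p$.
\end{theorem}

\begin{pf}
\emph{The character.} For $\nu\in P$ with $\nu(h)=0$, both $L(\nu)\tw V$ and
$V\tw L(\nu)$ are isomorphic to $L(\nu+\omega)$. There is therefore a unique
isomorphism $\xi_\nu$ between them of the form
\[v_\nu\ten x\mapsto x\ten v_\nu,\qquad
v_\nu\ten y\mapsto\zeta(\nu)\,y\ten v_\nu.\]
Since $L(\nu)\tw L(\nu')\cong L(\nu+\nu')$, associativity implies that $\zeta$ is a
character of $\ker h$. The morphism $(1\ten\varphi)(w\ten1)$ is equal to
$ac'\xi_\delta$, and this gives $\zeta(\delta)=a'c/ac'$. Define $\chi$ on
$P=\IZ\omega\oplus\ker h$ by
\begin{equation}\label{eq:chi}
\chi(\omega)=-a'/a\aand\chi|_{\ker h}=\zeta.
\end{equation}
Then $\chi(\omega-\alpha)=\chi(\delta)/\chi(\omega)=-c/c'$, and $\chi(\alpha)=p$.

\emph{The operators on words.} Make $V$ into a $\chi$--module by $Fx=y$ and
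$Ey=\chi(\omega-\alpha)x$. Let $E,F$ act by zero on the $L(\nu)$ with $\nu(h)=0$. A
\emph{word} is a $\tw$--product of these modules. It is a $\chi$--module by
\eqref{eq:Delta}. Up to invertible factors, we have
\begin{gather*}
Ew=(a\chi(\omega)+a')\,x\ten x,\qquad Fw=(a\chi(\omega)+a')\,y\ten y,\\
\varphi E(y\ten y)=c+c'\chi(\omega-\alpha),\qquad
\varphi F(x\ten x)=c+c'\chi(\omega-\alpha).
\end{gather*}
All four vanish, so $w$ and $\varphi$ commute with $E,F$. The map $\xi_\nu$ commutes
with $E,F$ if and only if $\chi(\nu)=\zeta(\nu)$, which holds by \eqref{eq:chi}.

Let $V^n=V\tw\cdots\tw V$. Let $Z_n\subseteq V^n$ be the intersection of the kernels
of the $\varphi_{k,k+1}$, and $N_n$ the sum of the images of the $w_{k,k+1}$. Both are
stable under $\g$ and under $E,F$. Write $V^n=L\oplus L'$, where $L\cong L(n\omega)$
and $L'$ is the sum of the other isotypic components. For weight reasons,
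$L\subseteq Z_n$ and $N_n\subseteq L'$.

Since $a,a'$ are invertible, each weight space of $V^n/N_n$ is cyclic. It surjects
onto a weight space of $V^n/L'$, which is free of rank one, and so $N_n=L'$. Since
$c,c'$ are invertible, the coefficients of a weight vector of $Z_n$ in the monomial
basis are fixed invertible multiples of any one of them. A generator of a weight
space of $L$ has an invertible coefficient, and so $Z_n=L$.

\emph{The natural operators.} Every $L(\lambda)$ is isomorphic to a unique
$L(\nu)\tw Z_n$. Transporting $E,F$ defines natural operators
$E^\natural,F^\natural$. We claim that these agree with $E,F$ on every word, and argue
by induction on the number $n$ of factors $V$.

Using the $\xi_\nu$, we reduce to the word $L(\nu)\tw V^n$. On $L(\nu)\tw Z_n$, the
claim holds by definition. The complement $L(\nu)\tw N_n$ is a sum of images of words
with $n-2$ factors $V$, under maps which commute with both pairs of operators. This
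proves the claim. Since every $L(\lambda)$ is a summand of a word, the operators
$E^\natural,F^\natural$ satisfy \eqref{eq:rel} and \eqref{eq:Delta}.

\emph{Admissibility.} The operator $E$ maps $(V^n)_{n\omega-\alpha}$ onto
$\K x^{\ten n}$, and kills $(N_n)_{n\omega-\alpha}$. The vector $Fx^{\ten n}$ has an
invertible coefficient, so it generates $(Z_n)_{n\omega-\alpha}$. Thus
$EFx^{\ten n}$ generates $\K x^{\ten n}$, and $(n)_p$ is invertible by \eqref{eq:rel}.

\emph{Uniqueness.} Natural operators commute with $w$ and $\xi_\nu$, which forces
\eqref{eq:chi}. The operators $E,F$ are then determined on $V$, hence on all words,
and hence on all $L(\lambda)$.
\end{pf}

\section{Gluing}\label{s:glue}

In this section, $B$ is again arbitrary, and $J$ is as in \ref{ss:tw}. We show that
quantum groups of rank one which are compatible with the same $J$ generate a
quantum group of type $B$.

\subsection{The gluing theorem}\label{ss:glue}

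The following result does not require $J$ to be associative.

\begin{theorem}
For each $i\in B$, let $\chi_i$ be a character of $P$ such that $(n)_{p_i}$ is
invertible for all $n\geq1$. Let $E_i,F_i$ be natural operators of weights
$\alpha_i,-\alpha_i$ which satisfy \eqref{eq:rel} for $j=i$, and act on all products
$\tw$ by \eqref{eq:Delta}. Then, the following holds.
\begin{enumerate}
\item The family $\chi$ is admissible, and \eqref{eq:rel} holds for all $i,j$.
\item The module $L(\lambda)_{\lambda-\gamma}$ is spanned by the
$F_{\mathbf j}v_\lambda$, and the relations between these are given by the kernel of
$\mathsf{Sh}_{\lambda,\gamma}$. If $\gamma\neq0$, it contains no non--zero vector
killed by all $E_i$.
\item A $\K$--linear map between objects of $\cO$ is $\g$--linear if and only if it
is a morphism of $\chi$--modules.
\item Let $y\in L(\lambda)_{\lambda-\gamma}$, and $\mu(h_i)\geq\hgt\gamma$ for all $i$.
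Then $y\ten v_\mu$ is the component in $L(\lambda)\ten v_\mu$ of a highest weight
vector for $\g$ in $L(\lambda)\tw L(\mu)$.
\end{enumerate}
\end{theorem}

\begin{pf}
For $i\neq j$, set $X_{ij}=[E_i,F_j]$. This is a natural operator of weight
$\alpha_i-\alpha_j$. Neither $\mu+\alpha_i-\alpha_j$ nor $\mu-\alpha_i+\alpha_j$ is a weight
of $L(\mu)$. Hence $X_{ij}$ kills $v_\mu$, and its image in $L(\mu)$ has no component
along $v_\mu$. By naturality, $X_{ij}$ and $E_i$ kill every highest weight vector for
$\g$ in every object of $\cO$.

\emph{Step 1.} We prove that $c_{ij}=0$. Let $\lambda=\omega_i+\omega_j$ and
$v=v_\lambda$. By \eqref{eq:rel}, $F_iv$ and $F_jv$ generate their weight spaces. The
module $L(\lambda)\tw L(\lambda)$ has a summand $L(2\lambda-\alpha_i)$, with highest
weight vector
\[w=a\,F_iv\ten v+a'\,v\ten F_iv.\]
One of $a,a'$ is invertible, and $E_iw=0$ gives $a=-\chi_i(\lambda)a'$. Thus both
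are. Now expand $X_{ij}w=0$ by \eqref{eq:comm}. The component in
$v\ten L(\lambda)_{\lambda-\alpha_j}$ shows that $X_{ij}F_iv=0$. The component in
$L(\lambda)_{\lambda-\alpha_j}\ten v$ is then an invertible multiple of
$c_{ij}F_jv\ten v$. Hence $c_{ij}=0$, and $\chi$ is admissible.

\emph{Step 2.} Let $n\geq0$, and assume that all $X_{ij}$ vanish in depth less than
$n$ on all $L(\lambda)$. Let $\hgt\gamma\leq n$, and let $M$ be the free module on the
words of weight $\gamma$. The composition
\[M\longrightarrow L(\lambda)_{\lambda-\gamma}\longrightarrow M\]
of the maps $\mathbf j\mapsto F_{\mathbf j}v_\lambda$ and
$y\mapsto(E_{\mathbf i}y)_{\mathbf i}$ is $\mathsf{Sh}_{\lambda,\gamma}$. By Proposition
\ref{ss:char}, the first map is surjective and the second is injective modulo $\m$.
Since $\K$ is local, the first is surjective and the second is split injective. Thus
(2) holds in depth at most $n$, both over $\K$ and modulo $\m$.

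\emph{Step 3.} Keep the assumption of Step 2. Let $\hgt\gamma=n$, and $\mu(h_i)\geq n$
for all $i$. Let $Z$ be the module of highest weight vectors of weight
$\lambda+\mu-\gamma$ in $L(\lambda)\tw L(\mu)$. It is a free direct summand of that
weight space.

By complete reducibility, the rank of $Z$ is that of the
$\mathfrak n_-$--coinvariants of $L(\lambda)\ten L(\mu)$ of the same weight. In depth
at most $n$, the module $L(\mu)$ coincides with the Verma module
\cite[Cor.~10.4]{K}. Hence $Z$ has the same rank as $L(\lambda)_{\lambda-\gamma}$.

Let $\varepsilon:Z\to L(\lambda)_{\lambda-\gamma}$ take the component in
$L(\lambda)\ten v_\mu$. We claim that $\varepsilon$ is injective modulo $\m$. Let $z$ be a
non--zero element of $Z/\m Z$, and $z'$ its non--zero component of least depth in the
second factor. By \eqref{eq:Delta}, $E_iz=0$ implies $(K_i\ten E_i)z'=0$. By Step 2,
this least depth is zero, as claimed. It follows that $\varepsilon$ is bijective, which
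is (4) in depth $n$.

By Step 1, $X_{ij}$ acts on $L(\lambda)\tw L(\mu)$ as $X_{ij}\ten K_j'+K_i\ten X_{ij}$. For
$z\in Z$, the component of $X_{ij}z=0$ in $L(\lambda)\ten v_\mu$ is therefore an
invertible multiple of $X_{ij}\varepsilon(z)\ten v_\mu$. Hence $X_{ij}$ vanishes in depth
$n$. By induction, (1), (2) and (4) hold.

\emph{Step 4.} A $\g$--linear map commutes with all natural operators. Conversely,
let $f:L(\lambda)\to W$ be a morphism of $\chi$--modules. By (2), $f(v_\lambda)$ is a
highest weight vector for $\g$. There is thus a $\g$--linear map which agrees with $f$
on $v_\lambda$. By (2) again, it is equal to $f$. This proves (3).
\end{pf}

\subsection{Braidings}\label{ss:braid}

Keep the hypotheses of Theorem \ref{ss:glue}, and assume that $J$ is associative. A
braiding $\beta$ for $\tw$ satisfies
\[\beta(v_\lambda\ten v_\mu)=b(\lambda,\mu)\,v_\mu\ten v_\lambda\]
for some $b(\lambda,\mu)\in\K^\times$. By the hexagon axioms, $b$ extends to a
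bicharacter of $P$.

\begin{proposition}\hfill
\begin{enumerate}
\item If $\nu(h_i)=0$, then $b(\nu,\alpha_i)=\chi_i(\nu)^{-1}$.
\item The braiding $\beta$ is determined by $b$.
\end{enumerate}
\end{proposition}

\begin{pf}
If $z\in L(\lambda)\tw L(\mu)$ is a highest weight vector of weight $\lambda'$, then
naturality gives
\begin{equation}\label{eq:hex}
\beta_{23}\beta_{12}(v_\nu\ten z)=b(\nu,\lambda')\,z\ten v_\nu.
\end{equation}

(1) We may assume that $\nu$ is dominant. Since $F_iv_\nu=0$ and $\beta$ commutes with
$F_i$, we have
$\beta(v_\nu\ten F_iv_\lambda)=b(\nu,\lambda)\chi_i(\nu)F_iv_\lambda\ten v_\nu$. Now apply
\eqref{eq:hex} with $\lambda=\mu=\omega_i$ and $\lambda'=2\omega_i-\alpha_i$.

(2) Let $\beta'$ be another braiding with the same $b$, and set $d=\beta-\beta'$. Let
$n\geq1$, and assume that $d$ vanishes in total depth less than $n$ on all
$L(\nu)\tw L(\lambda)$. Let $y\in L(\lambda)$ be a weight vector of depth $n$, and choose
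a highest weight vector $z\in L(\lambda)\tw L(\mu)$ as in Theorem \ref{ss:glue} (4). By
\eqref{eq:hex},
\[d_{23}\beta_{12}(v_\nu\ten z)+\beta'_{23}\bigl(d(v_\nu\ten y)\ten v_\mu\bigr)=0.\]
By our assumption on $d$, the first term lies in $v_\lambda\ten L(\mu)\ten L(\nu)$. The
component of the second term whose first factor has depth $n$ therefore vanishes.
This means that $d(v_\nu\ten y)$ has no component in $L(\lambda)\ten v_\nu$.

On the other hand, $E_id(v_\nu\ten y)=dE_i(v_\nu\ten y)=0$ for all $i$. The argument of
Step 3 above shows that $d(v_\nu\ten y)=0$. Finally, $d$ vanishes in depth $n$ on the
images of the $F_i$. By \eqref{eq:Delta} and induction on the depth of the first
factor, these images and $v_\nu\ten L(\lambda)$ span $L(\nu)\ten L(\lambda)$. Thus $d$
vanishes in depth $n$.
\end{pf}

\section{Uniqueness of braided Coxeter structures}\label{s:main}

In this section, we prove the main theorem. We then specialise it to convergent and
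to formal deformations.

\subsection{The quantum group of a Coxeter structure}\label{ss:recon}

Fix once and for all the weights $\omega_i\in P_i$, and let $\C$ be a braided Coxeter
structure. By Lemma \ref{ss:nondeg}, each $J_i$ is non--degenerate. Let
$(\chi_i,\overline E_i,\overline F_i)$ be given by Theorem \ref{ss:rankone}, with the
normalisation
\begin{equation}\label{eq:pin}
\overline F_iv_{\omega_i}=S_iv_{\omega_i}.
\end{equation}
We regard $\chi_i$ as a character of $P_B$ for any $B\ni i$.

Let $\F\in\Mns(B)$ and $i\in B$. Choose $\G'\in\Mns(B,\{i\})$, and let $\G\in\Mns(B)$ be
its union with the unique element of $\Mns(\{i\})$. Define natural operators on
$\cO_B$ by
\[E_i^\F=\Upsilon_{\F\G}\,\overline E_i\,\Upsilon_{\F\G}^{-1}\aand
F_i^\F=\Upsilon_{\F\G}\,\overline F_i\,\Upsilon_{\F\G}^{-1}.\]
These do not depend on $\G'$, because the associator between two choices of $\G$ is
$\g_i$--linear.

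Since $J_\G=J_{\G'}J_i$ and $J_{\G'}$ is $\g_i$--linear, the operators
$\overline E_i,\overline F_i$ satisfy \eqref{eq:Delta} with respect to $J_\G$. Hence
$E_i^\F,F_i^\F$ satisfy it with respect to $J_\F$, and Theorem \ref{ss:glue} applies. Any
$V\in\cO_B$ thus becomes a $\chi$--module, which we denote by $V^\F$.

\begin{definition}
The \emph{invariants} of $\C$ are the following.
\begin{itemize}
\item The characters $\chi_i$.
\item The bicharacters $b_B$ of the braidings $J_\F^{-1}\beta_BJ_\F$, $\F\in\Mns(B)$. They
do not depend on $\F$, since $\Upsilon_{\G\F}$ acts on each $v_\lambda$ by a scalar.
\item The scalars $\sigma_i(\nu)$ by which $S_i$ acts on $L(\nu)$, for $\nu\in P_i$ with
$\nu(h_i)=0$.
\end{itemize}
\end{definition}

\subsection{The main theorem}\label{ss:main}

\begin{theorem}
Let $\C,\C'$ be braided Coxeter structures on $\{\cO_B\}$.
\begin{enumerate}
\item The family $\chi$ of $\C$ is admissible. For $\F\in\Mns(B)$, the functor
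$V\mapsto V^\F$ from $\cO_B$ to $\chi$--modules is fully faithful, with tensor structure
$J_\F$. Its essential image only depends on $\chi$. These functors are intertwined by
the $\Upsilon_{\G\F}$, and are compatible with restriction.
\item There is a twist from $\C$ to $\C'$ if and only if $\C$ and $\C'$ have the same
invariants.
\item Any two such twists differ by a unique gauge.
\end{enumerate}
\end{theorem}

\begin{pf}
(1) The first three assertions follow from Theorem \ref{ss:glue}. By transitivity,
$\Upsilon_{\G\F}$ is an isomorphism $V^\F\to V^\G$. Let $\F_1\in\Mns(B,B')$,
$\F_0\in\Mns(B')$ and $i\in B'$. The factorisation of the associators gives
$E_i^{\F_1\cup\F_0}=E_i^{\F_0}$, and likewise for $F_i$. This is the compatibility with
restriction.

(2) We write $V'^\F$ for the $\chi'$--module defined by $\C'$. Let $(u,\Theta)$ be a
twist. By \eqref{eq:twist}, the triple
$(\chi_i,u_i\overline E_iu_i^{-1},u_i\overline F_iu_i^{-1})$ has the properties of Theorem
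\ref{ss:rankone} for $J_i'$, and satisfies \eqref{eq:pin} for $S_i'$. It is therefore
the triple attached to $\C'$. Hence $\chi=\chi'$ and, by \eqref{eq:twist} again,
\begin{equation}\label{eq:iso}
u_\F:V^\F\to V'^\F\quad\text{is an isomorphism of $\chi$--modules for all }\F\in\Mns(B).
\end{equation}
Moreover, $u_\F\ten u_\F$ intertwines $J_\F^{-1}\beta_BJ_\F$ and $J_\F'^{-1}\beta'_BJ'_\F$. Since
$u_\F$ acts on each $v_\lambda$ by a scalar, $b_B=b'_B$ and $\sigma_i=\sigma_i'$.

Conversely, assume that the invariants agree. For each $B$, choose
$\F_B\in\Mns(B)$. By Theorem \ref{ss:glue} (2), there is a unique isomorphism of
$\chi$--modules $L(\lambda)^{\F_B}\to L(\lambda)'^{\F_B}$ which fixes $v_\lambda$. This defines a
natural operator $u_{\F_B}$. For $\F\in\Mns(B)$, set
\[u_\F=\Upsilon'_{\F\F_B}\,u_{\F_B}\,\Upsilon_{\F_B\F}\aand
\Theta_B=\Delta(u_\F)\,J_\F\,(u_\F\ten u_\F)^{-1}J_\F'^{-1}.\]
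Then \eqref{eq:iso} holds, and $\Theta_B$ does not depend on $\F$.

The operator $\Theta_B$ is an automorphism of the $\chi$--module $(V\ten W)'^\F$, so it is
$\g_B$--linear by (1). Applying the formula for $\Theta_B$ twice, and using
$\Phi_BJ_{12,3}J_{12}=J_{1,23}J_{23}$ for both structures, we obtain
$\Phi_B\Theta_{12,3}\Theta_{12}=\Theta_{1,23}\Theta_{23}\Phi_B'$. Thus $\Theta_B$ is a tensor
structure on the identity functor. The braidings $\Theta_B^{-1}\beta_B\Theta_B$ and $\beta'_B$ of
$(\cO_B,\Phi_B')$ have bicharacters $b_B$ and $b_B'$. They are equal by Proposition
\ref{ss:braid}.

Next, for $\F_1\in\Mns(B,B')$, choose $\F_0\in\Mns(B')$ and set
$u_{\F_1}=u_{\F_0}^{-1}u_{\F_1\cup\F_0}$. By (1), this is an automorphism of the $\chi$--module
$V^{\F_0}$, and is therefore $\g_{B'}$--linear. In particular, it commutes with the natural
operators of $\cO_{B'}$. A change of $\F_0$ conjugates it by such an operator, so it does
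not depend on $\F_0$.

It follows that $u$ is multiplicative under unions. The first two identities
\eqref{eq:twist} hold by construction when $B'=\emptyset$. For $\F_1$, they follow by
comparing those for $\F_1\cup\F_0$ with those for $\F_0$.

It remains to match the local monodromies. Both $S_i'$ and $u_iS_iu_i^{-1}$ satisfy
\eqref{eq:coprod} for $\C'$. Hence $t=S_i'^{-1}u_iS_iu_i^{-1}$ has weight zero, and acts as
$t\ten t$ on the products $\tw$ defined by $J_i'$. Since $\sigma_i=\sigma_i'$, it is the
identity on modules of rank one. In the notation of \ref{ss:nondeg}, it fixes $x$ by
\eqref{eq:pin}. Since $t\ten t$ fixes $w$, it also fixes $y$. Thus $t$ is the identity on
all words, and $t=1$.

(3) Let $(u,\Theta)$ and $(\widetilde u,\widetilde\Theta)$ be two twists, and $\F\in\Mns(B)$. A gauge
relating them must be given by $z_B=\widetilde u_\F u_\F^{-1}$. By \eqref{eq:iso} and (1), this
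operator is $\g_B$--linear. By \eqref{eq:twist}, it does not depend on $\F$. Since a twist
is determined by the $u_\F$ with $\F\in\Mns(B)$, $B\subseteq D$, the gauge $z$ maps the first
twist to the second.
\end{pf}

\subsection{Convergence}\label{ss:conv}

The invariants are compatible with extension of scalars. Applying Theorem
\ref{ss:main} over $\IC\{\hbar\}$ and over $\IC[[\hbar]]$, we get the following.

\begin{corollary}
Let $\C,\C'$ be braided Coxeter structures whose matrix coefficients are convergent
series in $\hbar$. Any formal twist from $\C$ to $\C'$ is gauge equivalent to one whose
matrix coefficients are convergent.
\end{corollary}

\subsection{Cartan twists}\label{ss:cartan}

Let now $\K=\sfk[[\hbar]]$ and $q=e^{\hbar/2}$. Assume that the invariant form is
non--degenerate on each $\h_B$, and let $\Omega_B$ be the Casimir tensor of $\g_B$. A
\emph{deformation structure} is a braided Coxeter structure such that
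$\beta_B=(1\,2)\circ\exp(\hbar\Omega_B/2)$, and $J_\F=1$ and $\Upsilon_{\G\F}=1$ modulo $\hbar$. The
universal structures of \cite{ATL2} are of this kind.

For $\F\in\Mns(B)$, let $j(\lambda,\mu)$ be the eigenvalue of $J_\F$ on $v_\lambda\ten v_\mu$. Then
\[b_B(\lambda,\mu)=q^{(\lambda,\mu)}a_B(\lambda,\mu),\qquad\text{where}\qquad
a_B(\lambda,\mu)=j(\lambda,\mu)/j(\mu,\lambda).\]
Thus $a_B$ is an alternating bicharacter with values in the uniquely divisible group
$1+\hbar\K$. We call the structure \emph{balanced} if $a_B=1$ for all $B$.

Consider a family of alternating bicharacters $\phi_B:P_B\times P_B\to1+\hbar\K$ such that
\begin{itemize}
\item[(a)] $\phi_\emptyset=1$, and $\phi_B(\cdot,\alpha_i)=\phi_i(\cdot,\alpha_i)$ for all $i\in B$,
\item[(b)] $\phi_i$ is trivial on $\ker h_i\times\ker h_i$.
\end{itemize}
We let $\phi_B$ act on $V_\lambda\ten W_\mu$ by $\phi_B(\lambda,\mu)$. In the spirit of \cite{R}, the
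\emph{Cartan twist} by $\phi$ replaces $J_\F$ by $J_\F\phi_B\phi_{B'}^{-1}$ for $\F\in\Mns(B,B')$. It
leaves $\Phi_B,\beta_B,\Upsilon_{\G\F}$ and $S_i$ unchanged, and hence the braid group actions
too.

\begin{lemma}
A Cartan twist of a deformation structure is a deformation structure, in which $a_B$
is replaced by $a_B\phi_B^2$.
\end{lemma}

\begin{pf}
By (a), the bicharacter $\phi_B\phi_{B'}^{-1}$ is trivial on the roots of $\g_{B'}$. It therefore
commutes with $\g_{B'}$, with $\Phi_{B'}$, and with the tensor structures defined on
$\cO_{B'}$. Since $J_\F$ and $\Upsilon_{\G\F}$ have weight zero, the axioms on $J_\F$ are
preserved. By (b), $\phi_i(s_i\lambda,s_i\mu)=\phi_i(\lambda,\mu)^{-1}=\phi_i(\mu,\lambda)$, so that
\eqref{eq:coprod} is preserved too. The last claim is clear.
\end{pf}

\subsection{Formal deformations}\label{ss:formal}

\begin{theorem}\hfill
\begin{enumerate}
\item Every deformation structure is a Cartan twist of a unique balanced one.
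\item A balanced structure has $\chi_i(\lambda)=q^{\epsilon_i(\alpha_i,\lambda)}$, for signs
$\epsilon_i$ which are constant on the connected components of $D$. The sign $\epsilon_i$ only
depends on $J_i$ modulo $\hbar^2$.
\item Two balanced structures with the same $\epsilon_i$ and $\sigma_i$ are related by a twist,
which is unique up to a unique gauge.
\item Assume that $\h_i=\sfk h_i$ for all $i$, and that $P_B/\sum_{i\in B}\IZ\alpha_i$ has rank at
most one for all $B$. Then every deformation structure is balanced and has
$\sigma_i=1$. It is therefore determined by the $\epsilon_i$.
\end{enumerate}
\end{theorem}

\begin{pf}
(1) By Lemma \ref{ss:cartan}, it suffices to check that $(a_B)$ satisfies (a) and (b).
By Proposition \ref{ss:braid}, $a_B(\nu,\alpha_i)=\chi_i(\nu)^{-1}=a_i(\nu,\alpha_i)$ if
$\nu(h_i)=0$. Since $2P_B\subseteq\IZ\alpha_i+\ker h_i$, this gives (a). If $\nu,\nu'\in\ker h_i$,
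then \eqref{eq:coprod} on $L(\nu)\ten L(\nu')$ shows that $b_i(\nu,\nu')/b_\emptyset(\nu,\nu')$ is
symmetric in $\nu,\nu'$. This gives (b).

(2) The character $\chi_i$ is equal to $1$ modulo $\hbar$, and is trivial on $\ker h_i$ by
Proposition \ref{ss:braid}. The ratio $r$ of Lemma \ref{ss:nondeg} is $-q^{-2d_i}$, so
that $p_i=q^{2\epsilon_id_i}$ for a sign $\epsilon_i$. This gives the formula for $\chi_i$. The sign
is determined by $p_i$ modulo $\hbar^2$, and hence by $J_i$ modulo $\hbar^2$. If $a_{ij}\neq0$,
admissibility implies that $\epsilon_i=\epsilon_j$.

(3) This follows from (2) and Theorem \ref{ss:main}.

(4) Here $P_i\cong\IZ$, so $a_i=1$. The only module of rank one in $\cO_i$ is the unit, and
$\sigma_i=1$ by \eqref{eq:coprod}. By (a), $a_B$ descends to an alternating bicharacter of a
group of rank at most one. Since $1+\hbar\K$ has no torsion, $a_B=1$.
\end{pf}

\begin{remark}
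Part (4) covers the diagrammatic subalgebras of a finite or affine $\g$ with its usual
weight lattice. In general, neither $a_B$ nor $\sigma_i$ can be dropped. Let $D$ have one
vertex, let $\g=\slt\oplus\sfk z$ be the extended algebra, with $z$ central, and let
$\h_\emptyset=0$. The Cartan twist by $\exp(\hbar^2(h\ten z-z\ten h))$ changes $a_D$. It does not
change the $R$--matrix, the local monodromy, or $J$ modulo $\hbar^2$. Replacing $S$ by
$Se^{\hbar z}$ changes $\sigma$ and none of the other data. Thus $\sigma$ has to be prescribed in
the universal case as well.
\end{remark}

\section{Oscillating connections}\label{s:osc}

In this section, we define the regularised holonomy of a connection with oscillating
coefficients, and factorise it along a wall. This is an analytic version of the
constructions of \cite{TL2,ATL3}. We set $\iota=\sqrt{-1}$.

\subsection{Setting}\label{ss:setting}

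Let $\cR$ be a finite set of linear forms on a real vector space. We work on the cone
where all of them are positive, and fix a point $x_0$ in it. Let $M$ be a
finite--dimensional complex vector space. For $\alpha\in\cR$, let $A_\alpha(t)$ be a finite sum
of terms $e^{\iota ct}X$, with $c\in\IR$ and $X\in\End M$. For any such sum $A(t)$, we write
$A^0=A(0)$, and $A^\infty$ for its constant term.

We assume that the three connections
\[d-\sfh\sum_\alpha A_\alpha(\alpha)\frac{d\alpha}\alpha,\qquad
d-\sfh\sum_\alpha A^0_\alpha\frac{d\alpha}\alpha,\qquad
d-\sfh\sum_\alpha A^\infty_\alpha\frac{d\alpha}\alpha\]
are flat for all $\sfh\in\IC$. Their parallel transports from $x$ to $x'$ are denoted by
$\Pi(x',x)$, $\Pi^0(x',x)$ and $\Pi^\infty(x',x)$.

\subsection{Estimates}\label{ss:est}

\begin{lemma}
Let $Y'=aY$ and $Z'=(a+b)Z$ on $[0,1]$, with $Y(0)=Z(0)=1$. Assume that
$\int_0^1(\|a\|+\|b\|)\leq L$, and that $I(\tau)=\int_0^\tau b$ has norm at most $\delta$ for all
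$\tau$. Then $\|Z(1)-Y(1)\|\leq\delta(1+2L)e^L$.
\end{lemma}

\begin{pf}
Integrate $(Y^{-1}(1-I)Z)'=Y^{-1}(aI-I(a+b))Z$, multiply by $Y(1)$, and use
$\|Y(1)Y(\tau)^{-1}\|\,\|Z(\tau)\|\leq e^L$.
\end{pf}

Let $T\to\infty$. We only use points at which every $\alpha$ lies between $T^{-3}$ and $T^3$.
Along a segment between two such points, $\int|d\alpha/\alpha|\leq6\log T$. If $\sfh$ lies in a
small enough disc, all the transports below are therefore $O(T^{1/100})$.

We write $X\approx X'$ if $X-X'=O(T^{-1/2})$, uniformly in $\sfh$. By the lemma, the products of
transports below are unchanged up to $\approx$ by each of the following operations on a
segment.
\begin{itemize}
\item[(i)] Replacing $A_\alpha(\alpha)$ by $A_\alpha^\infty$, if $1/\alpha=O(1/T)$ on the segment. Indeed,
$\int e^{\iota c\alpha}d\alpha/\alpha=O(1/T)$ on any part of it if $c\neq0$.
\item[(ii)] Replacing $A_\alpha(\alpha)$ by $A_\alpha^0$, if $\alpha=O(1/T)$ on the segment.
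\item[(iii)] Adding to the connection a form of $L^1$--norm $O(1/T)$.
\end{itemize}

\subsection{Regularised holonomy}\label{ss:J}

Let $a_T$ and $b_T$ be points such that $\alpha(a_T)=O(1/T)$ and $1/\alpha(b_T)=O(1/T)$ for all
$\alpha$. Set
\begin{equation}\label{eq:J}
J=\lim_{T\to\infty}\Pi^0(x_0,a_T)\,\Pi(a_T,b_T)\,\Pi^\infty(b_T,x_0).
\end{equation}
By flatness, (i) and (ii), the product does not depend on the choice of $a_T,b_T$ up to
$\approx$. In particular, it varies by $O(T^{-1/2})$ between $T$ and $2T$. Hence the limit
exists, and is independent of these choices. It is holomorphic near $\sfh=0$, where its
value is $1$.

For the connection $d-\sfh A(t)dt/t$ on $\IR_{>0}$ with $x_0=1$, we denote this limit by $J[A]$.
If $\Psi$ is a horizontal section, then $J[A]$ maps $\lim_{t\to\infty}t^{-\sfh A^\infty}\Psi(t)$ to
$\lim_{t\to0}t^{-\sfh A^0}\Psi(t)$.

\subsection{Factorisation}\label{ss:fact}

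Let $\alpha_*\in\cR$. Assume that $x_0=x_*+y$, where $\alpha_*(x_*)=1$, $\alpha_*(y)=0$, and
$\alpha(y)>0$ for all $\alpha\neq\alpha_*$. Set
\[A_*(t)=A_{\alpha_*}(t)\aand A'(t)=\sum_{\alpha\neq\alpha_*}A_\alpha(t\alpha(y)).\]
Let $\bullet$ be $0$ or $\infty$. For small $\sfh$, the restriction of the corresponding connection
to the line $y+sx_*$ has a unique solution $H^\bullet(s)s^{\sfh A_*^\bullet}$ such that $H^\bullet$ is
holomorphic at $0$ and $H^\bullet(0)=1$. Set $G^\bullet=H^\bullet(1)$.

\begin{proposition}
If $[A_*^0,A'(t)]=0$ and $[A'^\infty,A_*(t)]=0$ for all $t$, then
\[J=G^0\cdot J[A']\cdot J[A_*]\cdot(G^\infty)^{-1}.\]
\end{proposition}

\begin{pf}
Set $p(s,t)=sx_*+ty$. For $0<s\leq t$ and $\alpha\neq\alpha_*$, the value
$\alpha(p(s,t))=s\alpha(x_0)+(t-s)\alpha(y)$ is comparable to $t$. We may thus use in \eqref{eq:J} the
points $a_T=p(T^{-2},T^{-1})$ and $b_T=p(T,T^2)$. We join them through $c_T=p(T^{-2},T^2)$.

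Let $\Pi_*$ and $\Pi'$ be the transports in one variable defined by $A_*$ and $A'$. Between
$b_T$ and $c_T$, the terms with $\alpha\neq\alpha_*$ have $L^1$--norm $O(1/T)$. Hence
$\Pi(c_T,b_T)\approx\Pi_*(T^{-2},T)$. Between $c_T$ and $a_T$, the form $\alpha_*$ is constant. For
$\alpha\neq\alpha_*$, we have there $\alpha=t\alpha(y)+O(T^{-2})$ and $t\geq1/T$, so that
\[A_\alpha(\alpha)\,d\alpha/\alpha-A_\alpha(t\alpha(y))\,dt/t\]
has $L^1$--norm $O(1/T)$. Hence $\Pi(a_T,c_T)\approx\Pi'(T^{-1},T^2)$.

The hypotheses imply that $A_*^\bullet$ commutes with $A'^\bullet$. Joining $p(s,t)$ to $x_0$ through
$p(s/t,1)$, we find
\[\Pi^\bullet(x_0,p(s,t))=G^\bullet(s/t)^{-\sfh A_*^\bullet}H^\bullet(s/t)^{-1}
t^{-\sfh(A_*^\bullet+A'^\bullet)}\approx G^\bullet s^{-\sfh A_*^\bullet}t^{-\sfh A'^\bullet}\]
whenever $s/t=1/T$. This applies to both $a_T$ and $b_T$. Substitute these approximations
in \eqref{eq:J}, and use the hypotheses to reorder the factors. The result is
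\[G^0\cdot T^{\sfh A'^0}\Pi'(T^{-1},T^2)T^{2\sfh A'^\infty}\cdot
T^{2\sfh A_*^0}\Pi_*(T^{-2},T)T^{\sfh A_*^\infty}\cdot(G^\infty)^{-1}.\]
By \ref{ss:J}, the two middle factors tend to $J[A']$ and $J[A_*]$.
\end{pf}

\section{Monodromy of the Casimir connection}\label{s:casimir}

In this section, we combine Theorems \ref{ss:rankone} and \ref{ss:glue} with Proposition
\ref{ss:fact} to compute the monodromy of the Casimir connection. We take $\sfk=\IC$,
$B=D$ and $\h_D=\h$, and set $q^z=e^{\pi\iota\sfh z}$ and $q_i=q^{d_i}$.

\subsection{The Casimir connection}\label{ss:casimir}

For a positive root $\alpha$, let $\{e_\alpha^a\}$ and $\{f_\alpha^a\}$ be dual bases of $\g_\alpha$ and
$\g_{-\alpha}$. Set $\kappa_\alpha=\sum_af_\alpha^ae_\alpha^a$ and $r_\alpha=\sum_ae_\alpha^a\ten f_\alpha^a$. In
particular, $\kappa_{\alpha_i}=d_if_ie_i$. The normally ordered Casimir connection
\[\nabla=d-\sfh\sum_{\alpha>0}\kappa_\alpha\frac{d\alpha}\alpha\]
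is a finite sum on each weight space of a category $\cO$ module, and is flat
\cite{FMTV,ATL3}. We regard it as a connection on $\h/\bigcap_i\ker\alpha_i$. The $\alpha_i$ are
coordinates on this space, and define its real structure.

Let $x_0$ be the point with $\alpha_i(x_0)=1$ for all $i$, and set $y_i=x_0-h_i/2$. The segment
$y_i+sh_i/2$, $-1\leq s\leq1$, joins $s_ix_0$ to $x_0$, and meets no root hyperplane other than
$\alpha_i=0$. Let $\mathcal P_i$ be the transport of $\nabla$ from $s=1$ to $s=-1$ along this segment,
avoiding $s=0$ by a small half--circle in the upper half--plane. The \emph{equivariant
monodromy} \cite{ATL3,ATL4} maps the generators of the braid group to
\[\mathbf M_i=\widetilde s_i\,\mathcal P_i\,q_i^{h_i/2},\qquad\text{where}\qquad
\widetilde s_i=\exp(e_i)\exp(-f_i)\exp(e_i).\]
The last factor in $\mathbf M_i$ is a matter of normalisation. Indeed, conjugation by a
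character $t$ of the weights multiplies $\mathbf M_i$ on the right by $t(\alpha_i)^{-h_i}$, and the
$t(\alpha_i)\in\IC^\times$ are arbitrary.

\subsection{Quantum Weyl groups}

Let $q$ not be a root of unity. Lusztig's operator $\mathbf T_i=T''_{i,1}$ acts on an
integrable $U_q\g$--module as follows \cite[\S5.2]{L}. If $E_iv=0$ and $h_iv=nv$, then
\begin{equation}\label{eq:T}
\mathbf T_iF_i^{(k)}v=(-1)^{n-k}q_i^{(n-k)(k+1)}F_i^{(n-k)}v.
\end{equation}
These operators satisfy the braid relations \cite[\S39.4]{L}, and define the quantum
Weyl group action.

\subsection{The case of $\slt$}\label{ss:sl2}

Let $V_n$ be the simple $\slt$--module of dimension $n+1$, with basis $v_k=f^kv_0/k!$. Let
$\eta$ be a parameter, and set $\mathsf q=e^{\pi\iota\eta}$ and
$[m]=(\mathsf q^m-\mathsf q^{-m})/(\mathsf q-\mathsf q^{-1})$. Define a new basis of $V_n$ by
\begin{equation}\label{eq:u}
u_k=\mathsf q^{-k(n-k)/2}\prod_{m=1}^k\frac{\Gamma(1+\eta m)}{\Gamma(1+\eta(n+1-m))}\cdot v_k.
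\end{equation}
The scalar in \eqref{eq:u} is invariant under $k\mapsto n-k$. Define natural operators by
\[\overline Eu_k=[n-k+1]u_{k-1}\aand\overline Fu_k=[k+1]u_{k+1}.\]
Finally, set
\[\kappa(t)=fe\ten1+1\ten fe+e^{\iota t}e\ten f+e^{-\iota t}f\ten e,\]
and let $J=J[\kappa]$, with $\eta$ in place of $\sfh$.

\begin{proposition}
Over $\K=\IC\{\eta\}$, we have
\[J^{-1}\Delta(\overline E)J=\overline E\ten1+\mathsf q^h\ten\overline E\aand
J^{-1}\Delta(\overline F)J=\overline F\ten\mathsf q^{-h}+1\ten\overline F.\]
\end{proposition}

\begin{pf}
We first prove that $J$ is associative. Set
$\Omega(t)=h\ten h/2+e^{\iota t}e\ten f+e^{-\iota t}f\ten e$. Since $fe+h/2+h^2/4$ is central, the
difference $\kappa(t)-\Omega(t)$ is a constant scalar on each weight space of $V_m\ten V_n$. Hence
$J=J[\Omega]$.

On a triple tensor product, consider the forms $z_a-z_b$, $1\leq a<b\leq3$, on $\IR^3$, with
coefficients $\Omega_{ab}(t)$ and base point $x_0=(2,1,0)$. The connection form is closed. At
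each point, it is conjugate to the KZ form by $\exp(\iota\sum_az_ah^{(a)}/2)$. It is therefore
flat, and so are the KZ connection and the abelian connection defined by the
$\Omega_{ab}^\infty$.

Apply Proposition \ref{ss:fact} with $\alpha_*=z_1-z_2$ and $y=(1,1,0)$, and then with
$\alpha_*=z_2-z_3$ and $y=(2,1,1)$. Here $A'$ is $\Omega_{12,3}$ and $\Omega_{1,23}$ respectively, and the
hypotheses are clear. In both cases, $G^0$ is $\slt$--linear and $G^\infty=2^{\eta\Omega^\infty_{13}}$.
Comparing the two factorisations shows that $J_{1,23}J_{23}(J_{12,3}J_{12})^{-1}$ is
$\slt$--linear.

Since $J=1$ at $\eta=0$, it is non--degenerate. Let $(\chi,E,F)$ be given by Theorem
\ref{ss:rankone}, where $x,y$ is the basis $v_0,v_1$ of $V_1$. To identify this triple, we
compute $J$ on $V_n\ten V_1$.

Let $1\leq k\leq n$ and $l=n+1-k$. The function
$t^{\eta k(l+1)}(\psi_1\,v_k\ten x+\psi_2\,v_{k-1}\ten y)$ is horizontal for $d-\eta\kappa(t)dt/t$ if and
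only if
\[t\psi_1'=\eta k(e^{-\iota t}\psi_2-\psi_1)\aand t\psi_2'=\eta l(e^{\iota t}\psi_1-\psi_2).\]
The solution with $\psi_1(0)=\psi_2(0)=1$ is given by Kummer's function,
\[\psi_1=M(\eta k,1+\eta(n+1),-\iota t)\aand\psi_2=M(\eta l,1+\eta(n+1),\iota t).\]
This follows from $(z\partial_z+a)M(a,c,z)=aM(a+1,c,z)$ and $M(a,c,z)=e^zM(c-a,c,-z)$. For $a$ and
$c-1$ small and $z\to\pm\iota\infty$, we have $M(a,c,z)\sim(-z)^{-a}\Gamma(c)/\Gamma(c-a)$
\cite[\S13.7]{DLMF}. Hence $J^{-1}$ maps $v_k\ten x+v_{k-1}\ten y$ to
\[\Gamma(1+\eta(n+1))\left(\frac{\mathsf q^{-k/2}}{\Gamma(1+\eta l)}\,v_k\ten x+
\frac{\mathsf q^{l/2}}{\Gamma(1+\eta k)}\,v_{k-1}\ten y\right).\]

The vector $v_k\ten x+v_{k-1}\ten y$ is the image of $v_k$ under the embedding
$V_{n+1}\to V_n\ten V_1$, and $J$ is the identity on the two extreme weight spaces. In terms of
\eqref{eq:u}, we have thus shown that
\begin{equation}\label{eq:emb}
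V_{n+1}\to V_n\tw V_1,\qquad u_k\mapsto\mathsf q^{-k}u_k\ten x+u_{k-1}\ten y
\end{equation}
is a morphism.

For $n=1$, the image of \eqref{eq:emb} contains $F(x\ten x)=\chi(-\omega)y\ten x+x\ten y$. Hence
$\chi(\omega)=\mathsf q$, and $(\mathsf qE,F)=(\overline E,\overline F)$ on $V_1$. The map \eqref{eq:emb} commutes with
$E,F$ by naturality. It also intertwines $\overline E,\overline F$ with the operators \eqref{eq:Delta}
built from them, because $[m+1]=\mathsf q^{-m}+\mathsf q[m]=\mathsf q^m+\mathsf q^{-1}[m]$. By induction,
$(\mathsf qE,F)=(\overline E,\overline F)$ on every $V_n$.
\end{pf}

\subsection{The monodromy theorem}\label{ss:monodromy}

Let $\overline E_i,\overline F_i$ be the operators of \ref{ss:sl2} for the subalgebra
$\slt^{(i)}=\langle e_i,f_i,h_i\rangle$, with $\eta=d_i\sfh$. Let $H_i(s)s^{\sfh\kappa_{\alpha_i}}$ be the solution of
$\nabla$ on the line $y_i+sh_i/2$ such that $H_i$ is holomorphic at $0$ and $H_i(0)=1$. Set
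$G_i=H_i(1)$, and
\[E_i=G_i\,\overline E_i\,G_i^{-1}\aand F_i=G_i\,\overline F_i\,G_i^{-1}.\]

The eigenvalues of $\kappa_{\alpha_i}$ are integers. On a given weight space of $L(\lambda)$, the
operator $G_i$ is therefore defined, invertible and holomorphic in $\sfh$ outside a closed
discrete subset of $\IC$ contained in $\IQ\setminus\{0\}$. The same holds for the scalars in
\eqref{eq:u}. Thus $E_i$ and $F_i$ are holomorphic outside such a set.

\begin{theorem}
Let $\sfh\in\IC\setminus\IQ$, and let $\lambda$ be a dominant integral weight.
\begin{enumerate}
\item The operators $E_i,F_i$ make $L(\lambda)$ into the simple $U_q\g$--module of highest weight
$\lambda$.
\item For this action, $\mathbf M_i=\mathbf T_i\,q_i^{-h_i/2}$.
\end{enumerate}
In particular, the equivariant monodromy of $\nabla$ on $L(\lambda)$ is equivalent to the quantum
Weyl group action.
\end{theorem}

\begin{pf}
(1) We first work over $\K=\IC\{\sfh\}$. On a weight space of $L(\lambda)\ten L(\mu)$, set
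\[A_\alpha(t)=\kappa_\alpha\ten1+1\ten\kappa_\alpha+e^{\iota t}r_\alpha+e^{-\iota t}r_\alpha^{21}.\]
We take for $\cR$ a finite set of positive roots which contains the simple ones, and all
those with $A_\alpha\neq0$. The connections defined by $A^0_\alpha$ and $A_\alpha^\infty$ are the Casimir
connection of the tensor product, and the tensor product of the Casimir connections. The
form $\sum A_\alpha(\alpha)d\alpha/\alpha$ is closed, and at each point $x$ it is conjugate to
$\sum A^0_\alpha d\alpha/\alpha$ by $\exp(\iota x\ten1)$. All three connections are therefore flat, and
\eqref{eq:J} defines a natural operator $J$ of weight zero.

Apply Proposition \ref{ss:fact} with $\alpha_*=\alpha_i$ and $y=y_i$. Consider a coset of $\IZ\alpha_i$
which contains a positive root other than $\alpha_i$. The value $\alpha(y_i)$ is constant on it. The
sum of the $\g_\alpha$ over this coset is a finite--dimensional $\slt^{(i)}$--module, dual to the sum
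of the $\g_{-\alpha}$. The corresponding sums of the $\kappa_\alpha$ and of the $r_\alpha$ are therefore
$\slt^{(i)}$--invariant.

It follows that $A'(t)$ commutes with the diagonal action of $\slt^{(i)}$, and $A'^\infty$ with its
action on each factor. The hypotheses of Proposition \ref{ss:fact} hold, and
\[J=\Delta(G_i)\cdot J[A']\cdot J[A_*]\cdot(G_i\ten G_i)^{-1}.\]
Here $J[A']$ is $\slt^{(i)}$--linear, so it commutes with $\Delta(\overline E_i)$ and $\Delta(\overline F_i)$. Moreover,
$J[A_*]$ is the operator of \ref{ss:sl2}. By Proposition \ref{ss:sl2}, $E_i$ and $F_i$ act on the
products $\tw$ defined by $J$ through \eqref{eq:Delta}, with $\chi_i(\mu)=q_i^{\mu(h_i)}$.

Theorem \ref{ss:glue} now applies to $q_i^{-1}E_i$ and $F_i$, and gives
\[[E_i,F_j]=\delta_{ij}\frac{q_i^{h_i}-q_i^{-h_i}}{q_i-q_i^{-1}}\]
as germs at $\sfh=0$. On each weight space, both sides are holomorphic on a connected open
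set which contains $0$ and $\IC\setminus\IQ$. The relation thus holds for all $\sfh\notin\IQ$.

For such an $\sfh$, $q$ is not a root of unity. The $\chi$--module generated by $v_\lambda$ has the
simple $U_q\g$--module of highest weight $\lambda$ as a quotient. By Proposition \ref{ss:char}, this
quotient has the same character as $L(\lambda)$, which proves (1).

(2) Conjugation by $\widetilde s_i$ maps $\kappa_\alpha$ to $\kappa_{s_i\alpha}$ if $\alpha\neq\alpha_i$, and $\kappa_{\alpha_i}$ to
$\kappa_{\alpha_i}+d_ih_i$. Since $H_i$ commutes with $h_i$, the functions $\widetilde s_iH_i(-s)\widetilde s_i^{\,-1}$ and
$H_i(s)$ satisfy the same differential equation. Both are holomorphic and equal to $1$ at
$s=0$, so they coincide. Hence
\[\widetilde s_i\,\mathcal P_i=\widetilde s_i\,H_i(-1)\,e^{\pi\iota\sfh\kappa_{\alpha_i}}H_i(1)^{-1}
=G_i\,\widetilde s_i\,q_i^{f_ie_i}\,G_i^{-1}.\]

On $V_n$, we have $\widetilde s_iv_k=(-1)^{n-k}v_{n-k}$ and $e_if_iv_k=(n-k)(k+1)v_k$. By the symmetry of
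\eqref{eq:u}, the same formulae hold for the vectors $u_k=\overline F_i^{(k)}u_0$. Comparing with
\eqref{eq:T}, we get
\[\mathbf T_i=G_i\,\widetilde s_i\,q_i^{e_if_i}\,G_i^{-1}=\widetilde s_i\,\mathcal P_i\,q_i^{h_i},\]
which is (2). The last assertion follows on conjugating by a character $t$ with
$t(\alpha_i)=q_i^{1/2}$.
\end{pf}

\end{document}
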